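\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\plog}{\mathrm{polylog}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\h}{\mathsf H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\fro}[1]{\|#1\|_{\mathsf F}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Exact matrix completion at the degrees of freedom in polynomial time}
\author{Claude}
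\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $n_1\times n_2$ matrix of rank $r$ has $r(n_1+n_2-r)$ degrees of freedom, and fewer entries do not determine a generic one. Experiments have long suggested that efficient algorithms need barely more, while the known guarantees lose large constants and logarithms. We prove that this count is the true threshold for a product of two random factors with comparable dimensions. For every fixed $\eps>0$ and every rank between $\log^{C}n$ and $n/\log^{C}n$, a polynomial time algorithm recovers the matrix exactly from $(1+\eps)r(n_1+n_2-r)$ random entries. The corresponding statement holds for arrays whose slices have low rank in the Fourier domain. The algorithm is a cross-fitted form of alternating least squares, which uses nearly all the samples in every step and still has the independence that a sharp analysis requires.
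\end{abstract}

\section{Introduction}
Let $X\in\F^{n_1\times n_2}$, where $\F$ is $\R$ or $\C$. Suppose that only the entries in a set $\Omega$ are known, and let $\cP_\Omega$ set all other entries to zero. Matrix completion is the following task:
\[
\text{\it Recover $X$ from $\cP_\Omega(X)$, efficiently and with $|\Omega|$ as small as possible.}
\]
The task makes sense when $X$ belongs to a family of small dimension. That dimension, the number of degrees of freedom, is the yardstick for every recovery theorem. For $n\times n$ matrices of rank $r$ it is about $2nr$, and the theory begun by Cand\`es and Recht \cite{CR} now gives recovery from $O(\mu nr\log n)$ random entries, where $\mu$ measures incoherence. Chen, Gao and Wei \cite{CGW}, whose work is our starting point, placed the low rank structure in the Fourier domain. Their $d\times n$ matrices have a rank $r$ Hankel matrix at each frequency, hence $O(dr)$ degrees of freedom, and are recovered from $O(\mu dr\log^3(dn))$ entries.

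In these theorems the ratio of samples to degrees of freedom tends to infinity. We ask whether an efficient algorithm can bring it down to one. We show that it can, for random matrices of low rank and for random arrays with low rank slices in the Fourier domain.

\paragraph{Motivating example from phase transition experiments}
The usual benchmark for a completion algorithm is $X=UV^\h$ with independent Gaussian factors and a uniformly random $\Omega$. On this benchmark Tanner and Wei \cite{TW1,TW2} observed that simple nonconvex iterations succeed when $|\Omega|$ is very close to $r(n_1+n_2-r)$, far beyond the reach of nuclear norm minimization. Similar behavior has been reported for second order methods \cite{KV,ZN}. To our knowledge, no polynomial time algorithm has been proved to work in this regime.

\subsection{Methodology}
Alternating least squares takes an estimate $A$ of the factor $V$, regresses the observed part of each row of $X$ on $A$, and then exchanges rows and columns. It is hard to analyze because $A$ was computed from the same entries. The customary remedy is a fresh batch of samples for each step \cite{JNS,Hardt}, which multiplies the sample size by the number of steps.

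We divide the rows and the columns into $O(\log n)$ groups instead. To update one group of rows, we use an estimate computed recursively on the submatrix from which that group has been deleted. Each branch of the recursion deletes only a small fraction of the matrix, and only polynomially many submatrices occur. The outputs for different groups depend on each other in a way that we do not control. This does no harm, because the accuracy of the next regression is determined by properties that can be checked in each group separately. Our result is that
\begin{quote}\centering\em
$X$ can be recovered in polynomial time from $(1+\eps)\,r(n_1+n_2-r)$ random entries.
\end{quote}

\paragraph{A special example}
An idealized step explains the threshold. Let $V=\sqrt{1-s}\,A+\sqrt s\,B$, with $A$ and $B$ independent real Gaussian matrices, and let $u$ be a Gaussian vector. Regressing $m$ entries of $Vu$, indexed by $S$, on $A$ gives
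\[
\sqrt{1-s}\,u+\sqrt s\,A_S^{+}B_Su .
\]
The second term has covariance $\frac{sr}{m-r-1}I$. So the noise to signal ratio $s/(1-s)$ is multiplied by about $r/(m-r)$, whatever its size. If entries are observed with probability $p$, a row has about $pn_2$ of them and a column about $pn_1$. When both numbers exceed $r$,
\[
\frac{r}{pn_2-r}\cdot\frac{r}{pn_1-r}<1\quad\Longleftrightarrow\quad pn_1n_2>r(n_1+n_2).
\]
The proof realizes this calculation with estimates that are neither Gaussian nor made of independent rows.

\subsection{Related work}
\paragraph{Low rank matrix completion}
After a long sequence of improvements, including \cite{CT,Gross,Chen,DC}, the bound $O(\mu nr\log n)$ for nuclear norm minimization was recently proved in \cite{Hariri,Yan}. It has the optimal order for the worst incoherent matrix \cite{CT,Hariri}. Nonconvex methods with a sample size linear in $nr$ up to logarithms are given in \cite{CLY}. Keshavan, Montanari and Oh \cite{KMO} obtain approximate recovery from a large multiple of $nr$ entries.

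\paragraph{Sharp thresholds and message passing}
For dense Gaussian measurements of a square matrix of small rank, nuclear norm minimization needs about three times the degrees of freedom \cite{DGM}. Approximate message passing comes close to the optimal count in that model \cite{RG}, but its analysis relies on the dense random measurements. For sampled entries, nonrigorous calculations from statistical physics predict recovery at the counting bound \cite{KKMSZ}. Non-backtracking versions of alternating least squares appear in \cite{Kesh,GM}.

\paragraph{Low rank structure in the Fourier domain}
Besides \cite{CGW}, such structure is used in tensor completion via t-SVD \cite{ZA,LFLY}, where the guarantees also lose logarithmic factors. Both problems amount to demixing several low rank matrices from their combined measurements. Theorem~\ref{thm:array} treats the t-SVD model.

\paragraph{Techniques}
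Deleting part of the data to make an initial estimate independent of it is familiar from community detection \cite{MNS}. The recursion over sets of groups is a form of color coding \cite{AYZ}, and our first stage follows its use for counting self-avoiding walks in \cite{HS}. That the resolvent of a sample covariance matrix is governed by the concentration of quadratic forms is due to Bai and Zhou \cite{BZ}. The contribution here is to carry these ideas through logarithmically many nonlinear steps without losing the sharp constant.

\subsection{Organization}
Section~\ref{sec:pre} collects notation and tools, and Section~\ref{sec:main} states the results. Section~\ref{sec:outline} gives the algorithm and reduces its analysis to six lemmas, which are proved in Sections~\ref{sec:inj} and~\ref{sec:lemmas}. The appendices contain the lower bound, the extension to arrays and two auxiliary proofs.

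\section{Notation and Preliminaries}\label{sec:pre}
The $j$th row of a matrix $A$ is written $a_j^\h$, and we call $a_j$ a row vector of $A$. For a set or a sequence $S$ of indices, $A_S$ consists of the corresponding rows, with repetitions. We write $\|A\|$, $\fro A$, $\|A\|_*$ and $A^+$ for the spectral, Frobenius and nuclear norms and the pseudoinverse, and $P_A$ for the projection onto the column space. For matrices with the same $N$ rows,
\[
\Sigma_{AB}=\frac1NA^\h B=\frac1N\sum_ja_jb_j^\h .
\]

The accuracy $\eps$, a bound $\kappa$ on the aspect ratio and the law of the entries of the factors are fixed. We assume $n/\kappa\le n_1,n_2\le n$ with $n$ large. Constants, including those in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on these fixed data. Matrix error terms are measured in spectral norm. Put
\[
\ell=\log n,\qquad \gamma=\eps/10,\qquad \eta=\ell^{-30},\qquad \omega=\min\{r,n/r\}\ge \ell^{C_0}.
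\]
The symbol $\plog$ stands for $\ell^C$ with an absolute constant $C$, and $\delta$ stands for a bound of the form $\plog\cdot\omega^{-1/4}$. Both may change from line to line. The absolute constant $C_0$ is so large that each of the finitely many such bounds is at most $\eta^3$.

A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All such bounds are uniform, so polynomially many events can be intersected. Events of negligible probability will be dropped from expectations of variables whose second moments are polynomially bounded.

A law is \emph{admissible} if it is real and subgaussian with mean zero and variance one, or standard complex Gaussian. We use the following standard facts.

\begin{lemma}[\cite{Ver,RV,Tropp}]\label{lem:tools}
Let all dimensions and numbers of summands be at most $n^{O(1)}$.
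\begin{enumerate}
\item[(a)] If $u$ has independent admissible entries and $x,H$ are fixed, then w.o.p. $|x^\h u|\le\ell\|x\|$ and $|u^\h Hu-\tr H|\le\ell^2\fro H$.
\item[(b)] If $z_1,\dots,z_N\in\F^k$ are independent with subgaussian norm at most $\Lambda$, then with probability at least $1-2e^{-t}$,
\[
\Big\|\frac1N\sum_i(z_iz_i^\h-\E z_iz_i^\h)\Big\|\lesssim\Lambda^2\Big(\sqrt{\frac{k+t}N}+\frac{k+t}N\Big).
\]
\item[(c)] An $N\times r$ matrix $V$ with i.i.d. admissible entries and $N\ge(1+\gamma/2)r$ satisfies $\smin(V)^2\gtrsim N$ with probability at least $1-2e^{-cN}$.
\item[(d)] If $Y_i$ are independent centered matrices, $\|Y_i\|\le\Lambda$, and both $\sum\E Y_iY_i^\h$ and $\sum\E Y_i^\h Y_i$ have norm at most $\sigma^2$, then w.o.p. $\|\sum Y_i\|\lesssim\ell\sigma+\ell^2\Lambda$.
\end{enumerate}
\end{lemma}

By \emph{draws} we mean independent uniformly distributed row indices. If $S$ consists of $O(r)$ draws and $\Lambda\ge1$, then (d) gives
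\begin{equation}\label{eq:sub}
\|\Sigma_{AA}\|\lesssim1,\quad\max_j\|a_j\|^2\le\Lambda r\qquad\Longrightarrow\qquad\|A_S\|^2\lesssim\Lambda\ell^2r\quad\text{w.o.p.}
\end{equation}
The next two lemmas are proved in Appendix~\ref{app:aux}.

\begin{lemma}\label{lem:bd}
Let $f$ be a real function of $m\le n$ independent variables, with $|f|\le n^{O(1)}$. Suppose that resampling any one variable changes $f$ by at most $c$ w.o.p., where $c\ge n^{-O(1)}$. Then $|f-\E f|\lesssim c\ell\sqrt m$ w.o.p.
\end{lemma}

\begin{lemma}\label{lem:typ}
Let $N\asymp n$, $(1+\gamma)r\le m\lesssim r$ and $\rho=r/(m-r)$. An $N\times r$ matrix $V$ with i.i.d. admissible entries is w.o.p. \emph{typical}, in the following sense.
\begin{enumerate}
\item[(T1)] $\|\Sigma_{VV}-I\|\le\delta$, $\max_j\|v_j\|^2\le(1+\delta)r$, and $\|V_Q\|^2\lesssim n/\ell^2$ for every set $Q$ of at most $2N/\ell^3$ indices.
\item[(T2)] If $S$ consists of $m-1$ draws, then w.o.p. over $S$ we have $\smin(V_S)^2\gtrsim r$ and $v_j^\h(V_S^\h V_S)^{-1}v_j=\rho+o(1)$ for all $j\notin S$.
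\end{enumerate}
\end{lemma}

\section{Main results}\label{sec:main}
We count arithmetic operations on real numbers, and treat eigenvalue and singular value decompositions as operations of polynomial cost.

\subsection{Exact recovery guarantee}
\begin{definition}[Random factor model]
The matrix is $X=UV^\h$, where the entries of $U\in\F^{n_1\times r}$ and $V\in\F^{n_2\times r}$ are i.i.d. with an admissible law. Each entry belongs to $\Omega$ with probability $p$, independently of the others and of $X$.
\end{definition}

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ for which the following holds. Fix $\eps\in(0,1)$, $\kappa\ge1$ and an admissible law. Consider the random factor model with $n/\kappa\le n_1,n_2\le n$ and
\[
\log^{C_0}n\le r\le n/\log^{C_0}n .
\]
\begin{enumerate}
\item[(i)] Suppose $pn_1n_2\ge(1+\eps)r(n_1+n_2-r)$. Given $r$, $p$, $\Omega$ and $\cP_\Omega(X)$, a randomized algorithm produces matrices $Z_0,Z_1,\dots$, each at a cost of $n^{O(1/\eps^2)}$ operations, such that with probability $1-O(1/n)$,
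\[
\fro{Z_k-X}\le2^{-2^k}\qquad\text{for all }k\ge0 .
\]
\item[(ii)] Suppose $pn_1n_2\le(1-\eps)r(n_1+n_2-r)$ and the law has a density. Then every estimator, regardless of its running time, equals $X$ with negligible probability.
\end{enumerate}
\end{theorem}

Part (ii) is the familiar dimension count (Appendix~\ref{app:lower}). Part (i) says that in this model there is no gap, to first order, between what the data determine and what can be computed.

\begin{remark}
Incoherence alone would not suffice, because of the lower bound in \cite{CT}. Some growth of $r$ is also necessary: if $r=o(\log n)$, entire rows are unobserved at this sampling rate. We have not optimized $C_0$ or the running time. The nonzero singular values of $X$ are nearly equal in this model, and we make no claim for ill-conditioned matrices or for ranks proportional to $n$.
\end{remark}

\subsection{Extension to higher dimension}
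Consider an array $\cX\in\C^{n_1\times n_2\times d}$ whose discrete Fourier transform along the third index has slices of rank $r$:
\begin{equation}\label{eq:array}
\cX(:,:,k)=\sum_{a\in\Z_d}e^{2\pi\mathrm iak/d}\,U_aV_a^\h,\qquad k\in\Z_d .
\end{equation}
It has $dr(n_1+n_2-r)$ degrees of freedom. Single entries of $\cX$ are observed independently with probability $p$. Each observation mixes all $d$ frequencies, so the problem does not split into $d$ matrix problems.

\begin{theorem}\label{thm:array}
Let the factors in \eqref{eq:array} have independent standard complex Gaussian entries. Both parts of Theorem~\ref{thm:main} hold for $\cX$, under the same conditions on $p$, provided that $\log^{C_0}n\le dr\le n/\log^{C_0}n$.
\end{theorem}

Thus $(1+\eps)dr(n_1+n_2-r)$ entries suffice, and $r=1$ is allowed when there are enough frequencies. The proof is in Appendix~\ref{app:array}. The slices here are general low rank matrices. The Hankel constraint of \cite{CGW} defines a smaller family, whose sharp threshold we do not determine.

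\section{Proof outline of Theorem \ref{thm:main}}\label{sec:outline}
We first show that exact recovery follows from two conditions: injectivity on the tangent space, and an estimate with a polynomially small error. We then construct the estimate and validate it.

\subsection{Sufficient conditions for exact recovery}
For a matrix $Z$ of rank $r$, let $T_Z$ be the tangent space at $Z$ to the manifold of rank $r$ matrices. The projection onto its orthogonal complement is $H\mapsto(I-P_Z)H(I-P_{Z^\h})$. Put $T=T_X$. The Gauss--Newton iteration is
\begin{equation}\label{eq:GN}
Z_k'=\operatorname*{argmin}_{Z\in T_{Z_k}}\fro{\cP_\Omega(Z-X)},\qquad Z_{k+1}=\text{a best rank $r$ approximation of }Z_k'.
\end{equation}

\begin{lemma}\label{lem:GN}
Suppose that $\sigma_r(X)\ge1$, that $Z_0$ has rank $r$, and that
\begin{align}
\fro{\cP_\Omega(H)}&\ge n^{-2}\fro H\quad\text{for all }H\in T,\label{eq:inj}\\
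\fro{Z_0-X}&\le n^{-3}.\label{eq:close}
\end{align}
Then $\fro{Z_k-X}\le(6/n)^{2^k}$ for all $k$.
\end{lemma}

\begin{proof}
Let $Z=Z_k$ and $e=\fro{Z-X}\le n^{-3}$. The identity
\[
(I-P_Z)X(I-P_{Z^\h})=(I-P_Z)(X-Z)X^+(X-Z)(I-P_{Z^\h})
\]
shows that $\fro{X-\cP_{T_Z}X}\le e^2$. Also $\|P_Z-P_X\|=\|(I-P_Z)(X-Z)X^+\|\le e$, and likewise for the row spaces. Hence $\|\cP_{T_Z}-\cP_T\|\le2e$, and \eqref{eq:inj} holds on $T_Z$ with $n^{-2}/2$ in place of $n^{-2}$. Since $\cP_\Omega(Z_k'-\cP_{T_Z}X)$ is an orthogonal projection of $\cP_\Omega(X-\cP_{T_Z}X)$, we get $\fro{Z_k'-X}\le(2n^2+1)e^2$. Truncation at most doubles the error, so the new error is at most $6n^2e^2$. In particular $Z_{k+1}$ has rank $r$, and the claim follows by induction.
\end{proof}

\subsection{Constructing the initial estimate}\label{sec:alg}
The construction has levels $t=0,\dots,L$, among which is a distinguished even level $L_0<L-1$. Both $L_0$ and $L$ are of order $\ell/\gamma$. Define
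\[
m_i=\Big\lceil\frac{(1+\gamma)r(n_1+n_2)}{n_i}\Big\rceil,\qquad\rho_i=\frac r{m_i-r}\quad(i=1,2).
\]
Then $\rho_i\asymp1$ and
\begin{equation}\label{eq:rho}
\rho_1\rho_2\le(1+\gamma)^{-2}.
\end{equation}

\paragraph{Windows}
Divide the rows into $K=\lceil2L/\gamma\rceil$ groups of nearly equal size, and do the same for the columns. A \emph{window} $(I,J)$ of level $t$ is obtained by deleting at most $L-t$ groups in total. Thus $|I|\ge(1-\gamma)n_1$ and $|J|\ge(1-\gamma)n_2$. Each level has at most $4^K=n^{O(1/\eps^2)}$ windows, and we compute one output for each.

At odd levels the output has rows indexed by $I$. At even levels it has rows indexed by $J$. We describe odd levels, with $m=m_1$ and $\rho=\rho_1$. For even levels, replace $X$ by $X^\h$ and use $m_2,\rho_2$.

\paragraph{Samples}
Let $p_*=r(n_1+n_2)/(n_1n_2)$, so that $p\ge(1+9\gamma)p_*$. From $\Omega$ we extract independent Bernoulli sets: a main set $\Omega_0$ of rate $(1+8\gamma)p_*$, and for each level $t\ge1$ two holdout sets of rate $p_1=\gamma p_*/(2L)$. To do so, thin $\Omega$ to the rate of their union, and draw the membership pattern of each remaining entry from its conditional law. W.o.p. every row of every window contains at least $m_1$ entries of $\Omega_0$, and every column at least $m_2$.

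For each level, window and row $i\in I$ we need a sequence $S_i$ of $m$ draws from $J$. Order $J$ at random, placing first the columns $j$ with $(i,j)\in\Omega_0$. Generate $m$ auxiliary draws, and replace the $q$th distinct value by the $q$th element of this order. The order is a uniform permutation, so $S_i$ has exactly the law of $m$ draws. It uses observed entries only, except on the negligible event that the row has fewer than $m$ of them. On that event the algorithm stops, while in the analysis we let it read the missing entries.

\paragraph{Compression}
This subroutine takes an orthogonal projection $P$ on $\F^I$ and a \emph{pilot} $\widehat X\in\F^{I\times J}$. Using the two holdout sets $\Omega',\Omega''$ of the current level, restricted to the window, it forms
\[
X_1=\widehat X+p_1^{-1}\cP_{\Omega'}(X-\widehat X),\qquad X_2=\widehat X+p_1^{-1}\cP_{\Omega''}(X-\widehat X).
\]
It returns $\bar U\in\F^{I\times r}$ such that $\bar U\bar U^\h$ is the part belonging to the $r$ largest eigenvalues of the Hermitian part of $PX_1X_2^\h P/|J|$. Its purpose is to find $PU_I$ up to a rotation.

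\paragraph{Merging}
This subroutine takes a matrix $F_\cG\in\F^{\cG\times r}$ for each group $\cG\subset I$, a pilot, and $s\in(0,1)$. It obtains $\bar U$ by compression with the block diagonal projection $P=\diag(P_{F_\cG})$. If $s<\eta/2$ it returns $A=\bar U$. Otherwise it returns the matrix $A$ with blocks
\begin{equation}\label{eq:dither}
A_\cG=\sqrt{1-s}\,\bar U_\cG Q_\cG^{-1}+\Xi_\cG\big(I-(1-s)Q_\cG^{-1}\big)^{1/2},\qquad Q_\cG=\bar U_\cG^\h\bar U_\cG/|\cG|,
\end{equation}
where $\Xi$ is a new standard Gaussian matrix. Compression puts the groups into common coordinates, and the added noise gives them equal second moments.

\paragraph{Stage 1: walks}
Divide every column group into buckets of size between $\beta$ and $2\beta$, where $\beta=\lceil\sqrt{n/r}\rceil$. Let $P_0\in\R^{n_2\times n_2}$ be the projection that averages over each bucket, and let $k_J$ be the number of buckets in $J$. Put $F_0(I,J)=\frac{|J|}{k_J}(P_0)_J$. For $1\le t\le L_0$ and a row $i$ in the group $\cG$, put
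\begin{equation}\label{eq:walk}
F_t(I,J)(i,:)=\frac1m\sum_{j\in S_i}X_{ij}\,F_{t-1}(I\setminus\cG,J)(j,:).
\end{equation}
Since $F_t=F_tP_0$, each $F_t$ has rank $O(\sqrt{nr})$. At level $L_0$, apply compression on the column side with $P=P_{F_{L_0}(I,J)}$ and the zero pilot. In the resulting $\bar V\in\F^{J\times r}$, set to zero the rows of squared norm above $\ell^3r$. This is the output of level $L_0$.

\paragraph{Stage 2: one linear step}
At level $L_0+1$, for each group $\cG$ let $\Phi$ be the previous output for $(I\setminus\cG,J)$. Let $F_\cG$ have the row vectors
\begin{equation}\label{eq:lin}
f_i=\frac1m\Phi_{S_i}^\h V_{S_i}u_i .
\end{equation}
These are computable, because $V_{S_i}u_i$ lists the conjugates of observed entries. Merge with the zero pilot and $s=s_{L_0+1}$. Here and below $s_t=\tau_t/(1+\tau_t)$, and $\tau_{L_0+1}$ is a sufficiently large constant.

\paragraph{Stage 3: regressions}
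At a level $t>L_0+1$, for each group $\cG$ let $A$ be the previous output for $(I\setminus\cG,J)$. Let $F_\cG$ have the row vectors
\begin{equation}\label{eq:ridge}
f_i=(A_{S_i}^\h A_{S_i}+\lambda I)^{-1}A_{S_i}^\h V_{S_i}u_i,\qquad\lambda=ms_{t-1}/\ell .
\end{equation}
Let the pilot have the blocks $\widehat X_\cG=F_\cG A^\h$. Merge with $s=s_t$, where
\begin{equation}\label{eq:tau}
\tau_t=\sqrt{1+\gamma}\,\rho\,\tau_{t-1}.
\end{equation}
The only window of level $L$ is the whole matrix. We take $Z_0$ to be a best rank $r$ approximation of its pilot. If any operation is undefined, the algorithm stops.

\subsection{Validating the estimate and completing the proof}
The first lemma establishes \eqref{eq:inj}.

\begin{lemma}\label{lem:inj}
Under the assumptions of Theorem~\ref{thm:main}(i), \eqref{eq:inj} holds with probability $1-O(n^{-2})$.
\end{lemma}

For \eqref{eq:close} we need a deterministic substitute for the Gaussian assumption of the special example.

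\begin{definition}[Regularity]
Vectors $z_1,\dots,z_N$ with second moment $\Sigma=\frac1N\sum z_jz_j^\h$ are \emph{$\alpha$-regular} if
\[
\frac1N\sum_j|x^\h z_j|^2\,\big|z_j^\h Hz_j-\tr(H\Sigma)\big|\le\alpha r
\]
for every unit vector $x$ and every Hermitian $H$ with $\|H\|\le1$.
\end{definition}

The image of an $\alpha$-regular family under a linear map of norm $\Lambda$ is $\Lambda^4\alpha$-regular. The map may depend on the family in any way.

\begin{definition}[Accuracy]\label{def:acc}
A matrix $A\in\F^{J\times r}$ is \emph{$s$-accurate} for $V_J$ if $V_J=AC+\sqrt s\,B$ for some $C\in\F^{r\times r}$ and $B\in\F^{J\times r}$ such that the following holds within every group $\cG\subset J$. The vectors $(a_j,b_j)$ are $\eta$-regular and have squared norm at most $\ell r$, and
\[
\|\Sigma_{AA}-I\|\le\eta,\qquad\|\Sigma_{AB}\|\le\eta,\qquad\|\Sigma_{BB}\|\le1+\eta .
\]
\end{definition}

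In the next two lemmas all matrices are fixed, $V_J$ is typical, and $S$ consists of $m$ draws from $J$.

\begin{lemma}[Regression]\label{lem:reg}
Let $A$ be $s$-accurate for $V_J$, where $s\ge n^{-O(1)}$ and $1-s\gtrsim1$. With $\lambda=ms/\ell$, define $M$ by
\[
(A_S^\h A_S+\lambda I)^{-1}A_S^\h V_S=C+\sqrt s\,M .
\]
Then $\smin(C)^2\ge1-s-o(1)$, $\|\E M\|=o(1)$, $\|\E MM^\h\|\le\rho+o(1)$, and $\|M\|\le\plog$ w.o.p.
\end{lemma}

\begin{lemma}[Linear step]\label{lem:lin}
Let $\Phi\in\F^{J\times r}$ satisfy $\|\Sigma_{\Phi\Phi}\|\le\nu$ and $\max_j\|\phi_j\|^2\le\ell^3\nu r$. Put $C=\Sigma_{\Phi V_J}$ and define $M$ by $\frac1m\Phi_S^\h V_S=C+\sqrt\nu\,M$. Then $\E M=0$, $\|\E MM^\h\|\le(1+\delta)r/m$, and $\|M\|\le\plog$ w.o.p.
\end{lemma}

In both lemmas $M$ is always polynomially bounded, and changing one draw changes it by a matrix of rank at most two. So the following lemma applies to both.

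\begin{lemma}[Fresh rows]\label{lem:fresh}
Let $M\in\F^{r\times r}$ be a polynomially bounded function of $m$ draws, which changes by rank at most two when one draw changes. Suppose that $\|\E MM^\h\|\lesssim1$ and that $\|M\|\le\plog$ w.o.p. Let $z=(u,Mu,\xi)$, where $u$ has i.i.d. admissible entries, $\xi\in\F^r$ is standard Gaussian, and $M,u,\xi$ are independent. Then w.o.p. $N\asymp n/\ell$ independent copies of $z$ are $\delta$-regular and satisfy
\[
\max_i\|z_i\|^2\lesssim r,\qquad\Big\|\frac1N\sum_iz_iz_i^\h-\E zz^\h\Big\|\le\plog\sqrt{r/n}.
\]
\end{lemma}

The conclusion does not involve the regularity of the input. This is why errors do not accumulate over the levels. In the last two lemmas $U_I$ and $V_J$ are typical, and only the current holdout sets are random.

\begin{lemma}[Compression]\label{lem:comp}
Let $P$ have rank $O(\sqrt{nr})$, let $\smin(PU_I)^2\gtrsim n$, and let $\max_{ij}|\widehat X_{ij}-X_{ij}|\le\plog\sqrt{sr}$ with $s\le1$. Then w.o.p. compression returns
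\[
\bar U=PU_I\Theta+\cE,\qquad\text{where}\quad\Theta\Theta^\h=I+O(\delta),\quad P\cE=\cE,\quad\|\cE\|\le\delta\sqrt{sn}.
\]
\end{lemma}

\begin{lemma}[Merging]\label{lem:merge}
Let $0<\nu\lesssim\tau\lesssim1$ and $s=\tau/(1+\tau)$. Suppose that $F_\cG=U_\cG C^\h+\sqrt\nu\,W$ in each group, where the vectors $(u_i,w_i,\xi_i)$ satisfy the conclusions of Lemma~\ref{lem:fresh}. Here $C$, $W$ and the law of $M$ may depend on $\cG$. Suppose also that, for a constant $c>0$,
\[
\smin(C)\gtrsim1,\qquad\|\E M\|=o(1),\qquad\nu\|\E MM^\h\|\le(1-c)\,\tau\,\smin(C)^2,
\]
and that $\max_{ij}|\widehat X_{ij}-X_{ij}|\le\plog\sqrt{sr}$. Then w.o.p. merging returns an $s$-accurate matrix for $U_I$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By induction, the output for $(I,J)$ at level $t$ depends only on $U_I$, $V_J$, $\Omega_0\cap(I\times J)$, and the holdout sets and auxiliary randomness of levels up to $t$. Fix a group $\cG\subset I$, and condition on $V_J$ and on the previous output for $(I\setminus\cG,J)$. The triples $(u_i,S_i,\xi_i)$, $i\in\cG$, are then still independent, with their original laws. So Lemma~\ref{lem:fresh} applies in every group. The holdout sets of a level are independent of the inputs to its subroutines.

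All factors $U_I,V_J$ are typical w.o.p. There are polynomially many levels, windows and groups, so the statements below hold w.o.p. simultaneously.

\paragraph{Validating Stage 1}
For the analysis only, put $\Phi_t=F_tV$. The columns of $F_t(I,J)$ outside $J$ vanish, so $\Phi_t$ also depends only on the variables just listed. By \eqref{eq:walk}, its rows obey the recursion \eqref{eq:lin}. Let $\nu_0=4\beta$ and $\nu_t=2+\nu_{t-1}/\sqrt{1+\gamma}$, so that $1\le\nu_t\lesssim\sqrt{n/r}$. We claim that
\begin{equation}\label{eq:inv}
\|\Sigma_{\Phi_tV_J}-I\|\le(t+1)\ell^{-2},\qquad\|\Sigma_{\Phi_t\Phi_t}\|\le\nu_t,\qquad\max_j\|\Phi_t(j,:)\|^2\le\ell\nu_tr,
\end{equation}
with $U_I$ in place of $V_J$ when $t$ is odd.

For a bucket $Q$ let $g_Q=|Q|^{-1/2}\sum_{j\in Q}v_j$. These vectors are independent, with independent standardized subgaussian entries. Their number in $J$ is $k_J\asymp\sqrt{nr}$. Hence
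\[
\Sigma_{\Phi_0V_J}=\frac1{k_J}\sum_Qg_Qg_Q^\h=I+O(\delta),\qquad\Sigma_{\Phi_0\Phi_0}=\frac{|J|}{k_J}\Sigma_{\Phi_0V_J}.
\]
The rows of $\Phi_0$ have squared norm at most $4\beta\max_Q\|g_Q\|^2\lesssim\beta r$. This proves \eqref{eq:inv} for $t=0$.

Assume \eqref{eq:inv} at level $t-1$. By Lemma~\ref{lem:lin}, a group of rows of $\Phi_t$ equals $U_\cG C^\h+\sqrt{\nu_{t-1}}\,W$, where $w_i=M_iu_i$ and $\|C-I\|\le t\ell^{-2}=o(1)$. By Lemma~\ref{lem:fresh}, within this group,
\[
\|\Sigma_{\Phi_tU}-C\|\le\plog\sqrt{\nu_{t-1}r/n}\le\delta,\qquad\|\Sigma_{\Phi_t\Phi_t}\|\le1+o(1)+(r/m+\delta)\nu_{t-1}\le\nu_t ,
\]
and the squared row norms are $O(\nu_tr)$. Averaging over the groups proves \eqref{eq:inv}.

Choose $L_0$ so that $\nu_{L_0}\lesssim1$. With $P=P_{F_{L_0}}$ we have $\Phi_{L_0}^\h V_J=\Phi_{L_0}^\h PV_J$, so \eqref{eq:inv} gives $\smin(PV_J)^2\gtrsim n$. Also $|X_{ij}|\le2\ell\sqrt r$ by Lemma~\ref{lem:tools}(a). Lemma~\ref{lem:comp} with $s=1$ now yields $\|\Sigma_{\bar V\bar V}\|\le2$ and $\smin(\Sigma_{\bar VV_J})\gtrsim1$. At most $2|J|/\ell^3$ rows are set to zero, and by (T1) this changes $\Sigma_{\bar VV_J}$ by $o(1)$. Thus the output $\Phi$ satisfies the assumptions of Lemma~\ref{lem:lin} with $\nu=2$, and $\smin(\Sigma_{\Phi V_J})\gtrsim1$.

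\paragraph{Validating Stages 2 and 3}
We show that every output of a level $t>L_0$ is $s_t$-accurate. For $t=L_0+1$ this follows from Lemmas~\ref{lem:lin}, \ref{lem:fresh} and~\ref{lem:merge}, if the constant $\tau_{L_0+1}$ is large enough. This constant does not depend on $L/\ell$, which enters only the error terms.

By \eqref{eq:rho} and \eqref{eq:tau}, $\tau_{t+2}\le\tau_t/(1+\gamma)$ and $\tau_{t+1}\asymp\tau_t$. Hence $n^{-O(1)}\le\tau_t\lesssim1$ throughout. Suppose that the outputs of level $t-1$ are $s_{t-1}$-accurate. By Lemma~\ref{lem:reg}, the rows \eqref{eq:ridge} are $f_i=(C+\sqrt{s_{t-1}}\,M_i)u_i$, where $\|\E M\|=o(1)$ and
\[
\frac{s_{t-1}\|\E MM^\h\|}{\smin(C)^2}\le(\rho+o(1))\,\tau_{t-1}=\Big(\frac1{\sqrt{1+\gamma}}+o(1)\Big)\tau_t .
\]
The error of the pilot is $\widehat X_{ij}-X_{ij}=\sqrt{s_{t-1}}\,u_i^\h(M_i^\h a_j-b_j)$, and $u_i$ is independent of the vector in parentheses. Therefore
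\begin{equation}\label{eq:pilot}
\max_{ij}|\widehat X_{ij}-X_{ij}|\le\plog\sqrt{s_tr}.
\end{equation}
Lemmas~\ref{lem:fresh} and~\ref{lem:merge}, with $\nu=s_{t-1}$ and $\tau=\tau_t$, complete the induction.

Finally choose $L=O(\ell/\gamma)$ so that $\tau_L\le n^{-12}$. Then \eqref{eq:pilot} bounds each error of the last pilot by $n^{-5}$, which gives \eqref{eq:close}. We have $\sigma_r(X)\ge1$ by (T1), and \eqref{eq:inj} by Lemma~\ref{lem:inj}. Lemma~\ref{lem:GN} proves the convergence. Each window and each step of \eqref{eq:GN} costs a fixed power of $n$, which proves the bound on the running time.
\end{proof}

\section{Proof of Lemma \ref{lem:inj}}\label{sec:inj}
We bound the error of the best estimator of a random tangent vector from noisy entries, by deleting one row or column at a time. The contraction comes from the following fact.

\begin{lemma}\label{lem:loo}
Let $V\in\F^{N\times r}$ be typical, let $b$ be a fixed vector with $V^\h b=0$, and let $S$ consist of $m-1$ draws. Put $y=b-VV_S^+b_S$ if $\smin(V_S)\ge1$, and $y=b$ otherwise. Then $\E\|b-y\|^2=(\rho+o(1))\|b\|^2$, uniformly in $b$.
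\end{lemma}

\begin{proof}
Let $\|b\|=1$. By orthogonality, $b^\h y=1$ and $\|y\|^2=1+\|b-y\|^2$. We have $\E\|b_S\|^2\le m/N$, so (T1) and (T2) give $\E\|b-y\|^2\lesssim1$. Let $Q$ be the set of indices in $S$. Since $b-y$ lies in the column space of $V$, (T1) also gives $\|(b-y)_Q\|^2\le o(1)\|b-y\|^2$. Hence
\begin{equation}\label{eq:inS}
\E\big(\|b_Q\|^2+\|y_Q\|^2\big)=o(1).
\end{equation}

Add one more draw $j$, and fit $b$ by least squares on all $m$ draws. By the Sherman--Morrison formula, the residual at the last draw is $\theta_jy_j$, where $\theta_j=(1+v_j^\h(V_S^\h V_S)^{-1}v_j)^{-1}\in[0,1]$. The squared norm of the residual vector equals its inner product with the data. The draws are exchangeable, so up to a negligible error,
\[
\E\sum_{j=1}^N\theta_j^2|y_j|^2=\E\sum_{j=1}^N\theta_jy_j\bar b_j .
\]
By (T2), $\theta_j=(1+\rho)^{-1}+o(1)$ for $j\notin Q$. Together with \eqref{eq:inS}, this gives $(1+\rho)^{-2}\E\|y\|^2=(1+\rho)^{-1}+o(1)$, as required.
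\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inj}]
Consider the first $N_1$ rows and $N_2$ columns, where $n_i-N_i=O(\ell)$, and write $U,V,\Omega,T$ for the objects belonging to this submatrix. Let $\dot U,\dot V$ be independent standard Gaussian matrices, and put $H=\dot UV^\h+U\dot V^\h$. The data $\mathcal D$ consist of $U,V,\Omega$ and the entries of $H$ in $\Omega$, each perturbed by independent Gaussian noise of variance $\sigma^2=n^{-4}$. Let $\Delta=H-\E[H\mid\mathcal D]\in T$ and
\[
e_1(N_1,N_2)=\E\fro{\Delta P_V}^2,\qquad e_2(N_1,N_2)=\E\fro{P_U\Delta}^2 .
\]
Then $\E\fro\Delta^2\le e_1+e_2$, and $e_1,e_2\le2n^3$. We claim that
\begin{equation}\label{eq:cavity}
e_1(N_1,N_2)\le(\rho_1+o(1))\,e_2(N_1-1,N_2)+O(\sigma^2n^2).
\end{equation}

Use primes for the problem without the last row, and let $B=(I-P_V)(\dot V-\E[\dot V\mid\mathcal D'])$. Then $U'B^\h=P_{U'}\Delta'(I-P_V)$. By (T1) for $U'$, up to a negligible term,
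\[
N_1\E\fro B^2\le(1+o(1))\,e_2(N_1-1,N_2).
\]
The last row vector of $H$ is $h=V\dot u+\dot Vu$. Subtracting the known vector $(I-P_V)\E[\dot V\mid\mathcal D']u$ leaves $P_Vh+Bu$. Generate $m_1-1$ draws $S$ from the observed entries of this row, as in Section~\ref{sec:alg}, and estimate $P_Vh$ by applying $VV_S^+$ to these coordinates. The error is
\[
VV_S^+(Bu)_S+VV_S^+\zeta_S ,
\]
where $\zeta$ is the noise. On the negligible event that $V$ is atypical, the row has too few entries, or $\smin(V_S)<1$, we use the estimate zero.

The draws are independent of $(V,B,u)$, the vector $u$ is independent of $(V,B)$, and $V^\h B=0$. By Lemma~\ref{lem:loo} the first term has mean square at most $(\rho_1+o(1))\E\fro B^2$. The second is uncorrelated with it and has mean square $O(\sigma^2n)$, by (T2). The conditional mean does at least as well as this estimator, and the rows are exchangeable. This proves \eqref{eq:cavity}.

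The same inequality holds with rows and columns exchanged. By \eqref{eq:rho},
\[
e_i(N_1,N_2)\le(1+\gamma)^{-1}e_i(N_1-1,N_2-1)+O(\sigma^2n^2).
\]
Iterating $O(\ell)$ times gives $\E\fro\Delta^2\lesssim\sigma^2n^2$ for the whole matrix.

Given $U$ and $V$, the matrix $H$ is Gaussian on $T$ with covariance $\mathcal K(Y)=YVV^\h+UU^\h Y$. W.o.p. $\smin(U),\smin(V)\ge1$, and then $\mathcal K\succeq I$ on $T$. Let $\mu$ be the least eigenvalue of $\cP_T\cP_\Omega\cP_T$ on $T$. The covariance of $\Delta$ given $U,V,\Omega$ is $(\mathcal K^{-1}+\sigma^{-2}\cP_T\cP_\Omega\cP_T)^{-1}$, whose trace is at least $\sigma^2/(\sigma^2+\mu)$. By Markov's inequality, $\mathbb P\{\mu\le\sigma^2\}\lesssim\sigma^2n^2=n^{-2}$.
\end{proof}

\section{Proofs of Lemmas \ref{lem:reg} to \ref{lem:merge}}\label{sec:lemmas}
\subsection{Proof of Lemma \ref{lem:reg}}
The moment bounds of Definition~\ref{def:acc} also hold over all of $J$. Expanding $\Sigma_{V_JV_J}=I+O(\delta)$ gives $\|C\|\lesssim1$ and $C^\h C\succeq(1-s-o(1))I$. Put $G=(A_S^\h A_S+\lambda I)^{-1}$ and $R=GA_S^\h B_S$. Then
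\[
M=R-\lambda s^{-1/2}GC .
\]
A subscript ``$-$'' refers to the first $m-1$ draws, and $(a,b)$ are the row vectors of the last draw. With $\theta=(1+a^\h G_-a)^{-1}$ we have
\begin{equation}\label{eq:SM}
G\preceq G_-,\qquad Ga=\theta G_-a,\qquad R=R_-+Ga\,(b-R_-^\h a)^\h .
\end{equation}

\paragraph{Crude bounds}
By \eqref{eq:sub}, $\|B_S\|^2\lesssim\ell^3r$ w.o.p. If $s\ge\ell^{-4}$, then $\|G_-\|\le1/\lambda\le\ell^5/m$. If $s<\ell^{-4}$, then (T2) gives
\[
\smin(A_-C)\ge\smin(V_-)-\sqrt s\,\|B_-\|\gtrsim\sqrt r\quad\text{w.o.p.},
\]
so $\|G_-\|\lesssim1/m$. Since $\|GA_S^\h\|^2\le\|G\|$, in both cases we have w.o.p.
\begin{equation}\label{eq:crude}
\|G_-\|\le\ell^5/m,\qquad\|R\|+\|R_-\|\lesssim\ell^4 .
\end{equation}
Moreover,
\begin{equation}\label{eq:bias}
(\lambda s^{-1/2}GC)(\lambda s^{-1/2}GC)^\h\preceq\|C\|^2\frac\lambda s\,G=\|C\|^2\frac m\ell\,G .
\end{equation}
Hence $\|M\|\lesssim\ell^4$ w.o.p.

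\paragraph{Consequences of regularity}
Resampling one draw changes $G_-$ by rank at most two. By Lemma~\ref{lem:bd}, w.o.p. $\tr G_-$ is within $\delta$ of its mean $g$. Put $\bar\theta=1/(1+g)$. Condition on first $m-1$ draws for which this and the bounds on $G_-,R_-$ in \eqref{eq:crude} hold. Let $\E'$ be the average over the last draw, and let $y,y'$ be any vectors determined by the first $m-1$ draws.

In each group, the form $a^\h G_-a$ has mean $g+O(\ell^5\eta)$, and the Hermitian form $\chi=\mathrm{Re}\,b^\h(b-R_-^\h a)$ has mean at most $r+O(\ell^4\eta r)$. Applying regularity group by group, we obtain
\begin{equation}\label{eq:key}
\E'|y^\h a|^2|\theta-\bar\theta|\lesssim\ell^5\eta\|y\|^2,\qquad\E'|y^\h a|^2(\chi-r)_+\lesssim\ell^4\eta r\|y\|^2 .
\end{equation}
Since $|\theta-\bar\theta|\le1$, the first bound and the Cauchy--Schwarz inequality allow us to replace $\theta$ by $\bar\theta$ in bilinear expressions:
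\begin{equation}\label{eq:bil}
\big|\E'\theta\,y^\h a\,a^\h y'-\bar\theta\,y^\h y'\big|+\big|\E'\theta\,y^\h a\,b^\h y'\big|\lesssim\ell^3\sqrt\eta\,\|y\|\|y'\|=\ell^{-12}\|y\|\|y'\| .
\end{equation}

\paragraph{The resolvent}
Let $x$ be a unit vector. We have $GA_S^\h A_S=I-\lambda G\preceq I$. By exchangeability, \eqref{eq:SM}, \eqref{eq:crude} and \eqref{eq:bil},
\[
1\ge m\,\E\big[\theta\,x^\h G_-a\,a^\h x\big]=m\bar\theta\,x^\h(\E G_-)x+O(\ell^{-7}).
\]
Summing over an orthonormal basis gives $m(1-\bar\theta)=m\bar\theta g\le(1+o(1))r$. Thus $m\bar\theta\ge(1-o(1))(m-r)$, and
\begin{equation}\label{eq:EG}
\|\E G\|\le\|\E G_-\|\le\frac{1+o(1)}{m-r}.
\end{equation}

\paragraph{The moments of $R$}
For unit vectors $x,x'$, \eqref{eq:bil} gives
\[
x^\h(\E R)x'=m\,\E\big[\theta\,x^\h G_-a\,b^\h x'\big]=O(\ell^{-7}).
\]
Next, by exchangeability and \eqref{eq:SM},
\[
\E\,x^\h RR^\h x=m\,\E\big[x^\h Ga\,b^\h R^\h x\big]=m\,\mathrm{Re}\,\E\big[\theta\,x^\h G_-a\,b^\h R_-^\h x\big]+m\,\E\big[|x^\h Ga|^2\chi\big].
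\]
The first term is $O(\ell^{-3})$, by \eqref{eq:crude} and \eqref{eq:bil}. For the second, use $\chi\le r+(\chi-r)_+$, $|x^\h Ga|\le|x^\h G_-a|$ and \eqref{eq:key}. It is at most
\[
rm\,\E|x^\h Ga|^2+O(\ell^{14}\eta)=r\,\E\,x^\h GA_S^\h A_SGx+o(1)\le r\|\E G\|+o(1)\le\rho+o(1).
\]
So $\|\E R\|=o(1)$ and $\|\E RR^\h\|\le\rho+o(1)$. By \eqref{eq:bias} and \eqref{eq:EG}, $\|\E(M-R)(M-R)^\h\|\lesssim1/\ell$. The same bounds therefore hold for $M$.\qed

\subsection{Proof of Lemma \ref{lem:lin}}
The matrix $\sqrt\nu M$ is the average of $m$ independent copies of the centered matrix $\phi_jv_j^\h-C$. Hence $\E M=0$, and by (T1),
\[
\nu\,\E MM^\h\preceq\frac1m\E\big[\|v_j\|^2\phi_j\phi_j^\h\big]\preceq(1+\delta)\frac rm\,\nu I .
\]
The last claim follows from $\|C\|\lesssim\sqrt\nu$ and \eqref{eq:sub}, applied to $\Phi/\sqrt\nu$ and to $V_J$.\qed

\subsection{Proof of Lemma \ref{lem:fresh}}
Let $\Sigma_0=\E zz^\h$, so that $\|\Sigma_0\|\lesssim1$. For Hermitian $H$ put $Y(H)=z^\h Hz-\tr(H\Sigma_0)$. Fix $H$ with $\|H\|\le1$. The nonzero blocks of $\E[zz^\h\mid M]$ are $I$, $M$, $M^\h$ and $MM^\h$. Resampling one draw changes this matrix by bounded rank, and so changes $\E[z^\h Hz\mid M]$ by at most $\plog$ w.o.p. Apply Lemma~\ref{lem:bd} to this conditional mean, and Lemma~\ref{lem:tools}(a) given $M$. This yields
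\begin{equation}\label{eq:Y}
|Y(H)|\le\plog\sqrt r\quad\text{w.o.p.},\qquad\E|Y(H)|\le\delta r .
\end{equation}
Taking $H=I$ gives $\max_i\|z_i\|^2\lesssim r$.

Replace $M$ by zero on the negligible event where its norm exceeds the assumed bound. W.o.p. the sample is unchanged, and the expectations change negligibly. Now $z$ has subgaussian norm at most $\Lambda=\plog$. Lemma~\ref{lem:tools}(b) bounds $\|\frac1N\sum z_iz_i^\h-\Sigma_0\|$ by $\plog\sqrt{r/n}$, both w.o.p. and in $L^q$ for $q=\ell^2$.

Let $\psi$ be a $1$-Lipschitz function with $\psi(0)=0$. Symmetrization, the contraction principle and desymmetrization \cite[Lemma 6.3 and Theorem 4.12]{LT} give
\[
\Big\|\sup_{\|H\|_*\le1}\Big|\frac1N\sum_i\psi(Y_i(H))-\E\psi(Y(H))\Big|\Big\|_{L^q}\le8\,\Big\|\sup_{\|H\|_*\le1}\Big|\frac1N\sum_iY_i(H)\Big|\Big\|_{L^q}\le\delta ,
\]
because the second supremum is the spectral norm just estimated. So the first supremum is at most $\delta$ w.o.p. We use this twice. With $\psi(t)=|t|$, the bound $\|H\|_*\le3r\|H\|$ and \eqref{eq:Y},
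\[
\frac1N\sum_i|Y_i(H)|\le\delta r\qquad\text{for all }\|H\|\le1 .
\]
With $\psi(t)=(t-\Lambda^2\ell^2)_+$ and $H=xx^\h$ the expectation is negligible. Thus, for $\Lambda'=\|\Sigma_0\|+\Lambda^2\ell^2$,
\[
\frac1N\sum_i\big(|x^\h z_i|^2-\Lambda'\big)_+\le\delta\qquad\text{for all unit vectors }x .
\]
Since $|Y_i(H)|\lesssim r$ for $\|H\|\le1$, these two bounds give $\frac1N\sum_i|x^\h z_i|^2|Y_i(H)|\lesssim(\Lambda'+1)\delta r$. Replacing $\Sigma_0$ by the empirical second moment adds at most $\delta r$.\qed

\subsection{Proof of Lemma \ref{lem:comp}}
Let $k\asymp\sqrt{nr}$, and let $P$ and a fixed projection $\Pi$ on $\F^J$ have rank at most $k$. For $\iota=1,2$, the matrix $P(X_\iota-X)\Pi$ is a sum of independent centered multiples of the matrices $Pe_ie_j^\h\Pi$. Since $p_1\asymp r/(n\ell)$, each coefficient is bounded by $\plog\cdot n\sqrt{s/r}$ and has variance at most $\plog\cdot sn$. Both matrix variances are therefore at most $\plog\cdot snk$. Lemma~\ref{lem:tools}(d) gives, w.o.p.,
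\[
\|P(X_\iota-X)\Pi\|\le\plog\cdot n\sqrt s\,\big(\sqrt{k/n}+r^{-1/2}\big)\le\delta n\sqrt s .
\]
The same argument without the projections gives $\|X_\iota\|\le\plog\cdot n$. Now write
\[
P(X_1X_2^\h-XX^\h)P=P(X_1-X)X_2^\h P+PX(X_2-X)^\h P .
\]
For the first term, condition on $X_2$ and let $\Pi$ project onto the range of $X_2^\h P$. For the second, use the range of $X^\h P$. The sum has norm at most $\delta n^2\sqrt s$.

We have $PXX^\h P/|J|=YY^\h$, where $Y=PU_I\Sigma_{V_JV_J}^{1/2}$ has all its singular values of order $\sqrt n$. By Weyl's inequality, the $r$ eigenvalues retained by the subroutine are positive, so $P\bar U=\bar U$, and $\|\bar U\bar U^\h-YY^\h\|\le\delta n\sqrt s$. The matrix $\Theta_0=Y^+\bar U$ thus satisfies
\[
\Theta_0\Theta_0^\h=I+O(\delta\sqrt s),\qquad\bar U\Theta_0^\h=Y+O(\delta\sqrt{sn}).
\]
Its unitary polar factor $\Theta_1$ is within $O(\delta\sqrt s)$ of $\Theta_0$. Hence $\bar U=Y\Theta_1+O(\delta\sqrt{sn})$, and we take $\Theta=\Sigma_{V_JV_J}^{1/2}\Theta_1$.\qed

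\subsection{Proof of Lemma \ref{lem:merge}}
We work in one group and omit the subscript $\cG$. Call a matrix \emph{tame} if its row vectors are the images of $(u_i,w_i,\xi_i)$ under a single linear map of norm $O(1)$. If $A$ and $B$ are tame, the vectors $(a_i,b_i)$ are $\eta$-regular and have squared norm at most $\ell r$.

Put $D=\Sigma_{UU}^{-1}\Sigma_{UW}$, so that $\|D\|=o(1)$, and
\[
N=\sqrt{\nu/\tau}\,(W-UD)(C^\h+\sqrt\nu D)^{-1}.
\]
Then $N$ is tame, $\Sigma_{UN}=0$, and $\|\Sigma_{NN}\|\le1-c/2$. The matrix $F$ has the same column space as $U+\sqrt\tau N$. Consequently
\[
PU=(U+\sqrt\tau N)\Gamma,\qquad I-\Gamma=\tau(\Sigma_{UU}+\tau\Sigma_{NN})^{-1}\Sigma_{NN}.
\]
Since $s\asymp\tau$, both $PU$ and $s^{-1/2}(U-PU)$ are tame. The second moment of $U-PU$ is
\begin{equation}\label{eq:res}
\Sigma_{UU}(I-\Gamma)=\tau(I+\tau\Sigma_{NN})^{-1}\Sigma_{NN}+O(\delta\tau)\preceq(1-c')sI
\end{equation}
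for a constant $c'>0$. This holds in every group and $1-s\gtrsim1$, so $\smin(PU_I)^2\gtrsim n$. The full projection has rank at most $Kr\le\sqrt{nr}$.

Lemma~\ref{lem:comp} now gives $\bar U=PU\Theta+\cE$, with \emph{one matrix $\Theta$ for all groups}. Within a group, $\smin(U+\sqrt\tau N)^2\ge\smin(U)^2\gtrsim n/\ell$. Hence $\cE=(U+\sqrt\tau N)E'$ with $\|E'\|\le\delta\sqrt s$. It follows that $\bar U$ and
\[
B_0=s^{-1/2}(U-\bar U\Theta^{-1})=s^{-1/2}\big((I-P)U-\cE\Theta^{-1}\big)
\]
are tame. By \eqref{eq:res} and $P\bar U=\bar U$, with $Q=\Sigma_{\bar U\bar U}$,
\begin{equation}\label{eq:Q}
\big(1-(1-c')s-\delta\big)I\preceq Q\preceq(1+\delta)I,\qquad\Sigma_{\bar UB_0}=O(\delta),\qquad\|\Sigma_{B_0B_0}\|\le1 .
\end{equation}

If $s<\eta/2$, then $A=\bar U$. The decomposition $U=A\Theta^{-1}+\sqrt sB_0$ satisfies Definition~\ref{def:acc}, by \eqref{eq:Q}.

If $s\ge\eta/2$, then $\delta=o(s)$. By \eqref{eq:Q}, the matrix $\Psi=I-(1-s)Q^{-1}$ satisfies $0\preceq\Psi\preceq2sI$, so \eqref{eq:dither} is well defined and $A$ is tame. Put $C_*=\sqrt{1-s}\,\Theta^{-1}$, which is common to all groups, and
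\[
B=s^{-1/2}(U-AC_*)=B_0+s^{-1/2}\big(\bar U\Psi\Theta^{-1}-\Xi\Psi^{1/2}C_*\big).
\]
This matrix is tame as well. We have $\Sigma_{\Xi\Xi}=I+O(\delta)$, while $\Sigma_{\Xi U}$ and $\Sigma_{\Xi W}$ are $O(\delta)$. The matrix $\bar U$ is a bounded linear combination of $U$ and $W$ alone, so $\Sigma_{\Xi\bar U}=O(\delta)$ too. By \eqref{eq:Q}, $\Sigma_{\bar UU}=Q\Theta^{-1}+O(\delta)$. Therefore
\[
\Sigma_{AA}=(1-s)Q^{-1}+\Psi+O(\delta)=I+O(\delta),\qquad\Sigma_{AU}=C_*+O(\delta).
\]
Hence $\Sigma_{AB}=O(\delta/\sqrt s)$ and $s\Sigma_{BB}=I-C_*^\h C_*+O(\delta)=sI+O(\delta)$. Since $\delta/s=o(\eta)$, the matrix $A$ is $s$-accurate.\qed

\appendix
\section*{Appendix}
\section{Proof of Theorem \ref{thm:main}(ii)}\label{app:lower}
W.o.p. $|\Omega|<r(n_1+n_2-r)$. Fix such an $\Omega$ and the internal randomness of the estimator. The map $(U,V)\mapsto UV^\h$ is a submersion at factors of full rank, so $X$ has a density on the manifold of rank $r$ matrices. On this manifold $\cP_\Omega$ is real analytic. Outside a closed null set its rank is locally constant and smaller than the dimension of the manifold. There it is, in suitable local coordinates, a projection with fibers of positive dimension. The measurable set on which the estimator is correct meets each fiber at most once. By Fubini's theorem it is a null set.\qed

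\section{Proof of Theorem \ref{thm:array}}\label{app:array}
For the lower bound, apply Appendix~\ref{app:lower} to the product of $d$ manifolds. For the upper bound we lift the array to a block circulant matrix of rank $\bar r=dr$.

\paragraph{The lift}
Put $U=[U_0\cdots U_{d-1}]$, $V=[V_0\cdots V_{d-1}]$ and $D=\diag(e^{2\pi\mathrm ia/d}I_r)_{a\in\Z_d}$. Then $\cX_{ijk}=u_i^\h D^kv_j$. For a matrix $A$ with $\bar r$ columns, let $\widetilde A$ have the row vectors $D^ka_j$, indexed by pairs $(j,k)$. The matrices commuting with $D$ are the block diagonal ones, and we have three facts:
\begin{itemize}
\item The entry of $\widetilde U\widetilde V^\h$ at $((i,k),(j,k'))$ is $\cX_{i,j,k'-k}$. So row $(i,0)$ lists $\cX(i,:,:)$, and column $(j,0)$ lists $\cX(:,j,:)$.
\item $\Sigma_{\widetilde A\widetilde B}$ is the block diagonal part of $\Sigma_{AB}$.
\item If $C$ is block diagonal, the lift of $AC$ is $\widetilde AC$.
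\end{itemize}

\paragraph{The algorithm}
Keep the sampling rates of Section~\ref{sec:alg}, and use $\bar r$ in place of $r$ in all other parameters and in the definitions. This is consistent, since $p_*n_2d=\bar r(n_1+n_2)/n_1$. Draw $S_i$ from $J\times\Z_d$, and evaluate \eqref{eq:lin} and \eqref{eq:ridge} on the lifted matrices. The pilot is $\widehat\cX_{ijk}=f_i^\h D^ka_j$.

In Stage 1 keep a matrix $F_t^{(a)}$ for each frequency. Each starts from $F_0$ and is updated by \eqref{eq:walk} with the coefficients $e^{-2\pi\mathrm iak/d}\cX_{ijk}$, conjugated at even levels. Then $\Phi_t=[F_t^{(a)}V_a]_a$ obeys the lifted form of \eqref{eq:lin}. Compression, merging and truncation are performed at rank $r$, separately on each frequency slice $d^{-1}\sum_ke^{-2\pi\mathrm iak/d}\cX(:,:,k)$. The trimming at level $L_0$ acts on whole rows of length $\bar r$. In Definition~\ref{def:acc}, require $C$ to be block diagonal and impose the conditions on the lifts.

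\paragraph{The lemmas}
Lemma~\ref{lem:typ} holds for $\widetilde V$, with $Q\times\Z_d$ in place of $Q$ and the bound in (T1) multiplied by $d$. In (T2), ``$j\notin S$'' now means that no draw has first coordinate $j$. The proof is unchanged, because vectors $D^kv_j$ with distinct $j$ are independent standard Gaussian vectors. Lemmas~\ref{lem:reg} and~\ref{lem:lin} concern fixed finite families of vectors, and apply to the lifts as they stand.

Adding one to the second coordinate of every draw preserves the law of $S$ and replaces $M$ by $DMD^\h$. Hence $\E zz^\h$ in Lemma~\ref{lem:fresh} is invariant under conjugation by $\diag(D,D,D)$. That lemma applies to the independent vectors $z_i$. Each of the $d$ rotated copies of this family is then $\delta$-regular, with second moment close to the same matrix $\E zz^\h$. So the conclusions hold for the lift.

In Lemma~\ref{lem:comp}, the holdout error of one frequency slice is again a sum of independent multiples of the matrices $e_ie_j^\h$. Now $dp_1\asymp\bar r/(n\ell)$. The coefficients are therefore bounded by $\plog\cdot n\sqrt{s/\bar r}$, and their total variance at each position is at most $\plog\cdot sn$. The proof applies to each slice and gives a block diagonal $\Theta$. The proof of Lemma~\ref{lem:merge} then applies to the lifts, since all its coefficient matrices are block diagonal. This establishes \eqref{eq:pilot}, and hence \eqref{eq:close}.

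In Section~\ref{sec:inj}, let $T$ be the direct sum of the $d$ tangent spaces, let the projections act on each frequency, and use the Frobenius norm of the array. The last row of $H$ becomes the lifted vector $h=\widetilde V\dot u+\widetilde{\dot V}u$. Form $B$ separately for each frequency, so that $\widetilde V^\h\widetilde B=0$. Lemma~\ref{lem:loo} holds with $Q$ the set of all pairs whose first coordinate occurs in $S$. Applied to $b=\widetilde Bu$, it gives \eqref{eq:cavity} with the noise term $O(\sigma^2n^2d)$. Since $d\le n$, \eqref{eq:inj} fails with probability $O(1/n)$. Finally, the proof of Lemma~\ref{lem:GN} applies to the direct sum, because the normalized Fourier transform is unitary.\qed

\section{Auxiliary technical lemmas}\label{app:aux}
\begin{proof}[Proof of Lemma~\ref{lem:bd}]
Let $f^{(k)}$ be $f$ with the $k$th variable resampled, and let $\E_k$ be the expectation given the first $k$ original variables. Then $f-\E f=\sum_k\E_k(f-f^{(k)})$. Clip each $f-f^{(k)}$ to the interval $[-c,c]$. This changes the sum by a variable of negligible $L^1$ norm. Given the first $k-1$ variables, $f-f^{(k)}$ has a symmetric law. So the new summands are martingale differences bounded by $c$, and Azuma's inequality applies.
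\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:typ}]
The first two claims of (T1) follow from Lemma~\ref{lem:tools}(a) and (b). For the third, apply (b) with $t=3n/\ell^2$ to each of the at most $e^{2n/\ell^2}$ sets $Q$ of maximal size.

We prove (T2) under the joint law of $V$ and $S$; Markov's inequality then gives the conditional statement. Each draw repeats an earlier index with probability at most $m/N=o(1)$. So w.o.p. the set $S'$ of first occurrences has $(1-o(1))m$ elements. By Lemma~\ref{lem:tools}(c), the matrices $G_Q=(V_Q^\h V_Q)^{-1}$ for $Q=S$, $S'$ and $S'\setminus\{j\}$ have norm $O(1/r)$. They differ from each other by rank $o(r)$, so their traces are within $o(1)$ of $g=\tr G_{S'}$. By Lemma~\ref{lem:tools}(a),
\[
v_j^\h G_Sv_j=g+o(1)\quad(j\notin S),\qquad v_j^\h G_{S'\setminus\{j\}}v_j=g+o(1)\quad(j\in S').
\]
The Sherman--Morrison formula gives $r=\sum_{j\in S'}v_j^\h G_{S'}v_j=m\big(\frac g{1+g}+o(1)\big)$. Hence $g=\rho+o(1)$.
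\end{proof}

\end{document}
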